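\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\operatorname{St}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\eps}{\varepsilon}

\title{Conjugacy in Artin--Tits groups of spherical type:\\ a polynomial algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the conjugacy decision and search problems can be solved in polynomial time in each Artin--Tits group of spherical type, the exceptional types included. The algorithm uses neither summit sets nor surfaces. We let the group act on a $\CAT(-1)$ space built from the complex hyperbolic structures of Couwenberg, Heckman and Looijenga. Although this space is not locally compact, its geodesics can be followed in polynomial time, and this confines a conjugating element to polynomially many cosets of smaller parabolic subgroups.
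\end{abstract}

\section{Introduction}

The {\it conjugacy decision problem} asks whether two given elements of a group are conjugate, and the {\it conjugacy search problem} asks for a conjugating element when they are. We study both in an Artin--Tits group
$$
A=A_S=\big\langle\, S \ \big|\ \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \ (s\neq t)\,\big\rangle
$$
of {\it spherical type}, which means that the Coxeter group $W$ is finite. Both problems are solvable in $A$ \cite{Garside,BS,Deligne}. However, these solutions and their refinements \cite{Gebhardt} enumerate a set of conjugates for which the general upper bound is exponential. Birman, Gebhardt and Gonz\'alez-Meneses \cite{BGGM1} began a program to find polynomial solutions, in braid groups and as far as possible in other Garside groups. In \cite{BGGM3} they settled the case of periodic braids, and expressed the hope of extending this to all spherical types. We treat all elements of all these groups.

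\begin{theorem}\label{T:main}
Let $A$ be an Artin--Tits group of spherical type. There is an algorithm which takes two words of length at most $l$, representing $x,y\in A$, and does the following in time polynomial in $l$.
\begin{enumerate}
\item[{\rm (1)}] It decides whether $x$ and $y$ are conjugate.
\item[{\rm (2)}] If they are, it writes down an element $g\in A$ with $g^{-1}xg=y$.
\end{enumerate}
\end{theorem}

In particular, conjugate elements are conjugate by an element of polynomial length. The proof also gives polynomial algorithms for intersections of parabolic subgroups, for parabolic closures, and for membership in a product of a fixed number of parabolic subgroups (Propositions~\ref{P:lists} and~\ref{P:closure}).

Beyond rank two, earlier polynomial algorithms for arbitrary elements rely on the description of braids as mapping classes. Calvez and Wiest \cite{CW4} solved the conjugacy problem for four strands. Nielsen--Thurston types, reduction systems and invariant foliations are computed in polynomial time in \cite{BW,Baroni,MSTY}, and Bell and Webb have announced a polynomial solution of the conjugacy problem for mapping classes of a fixed surface. These methods do not reach all spherical types: the groups of types $\mathbf E_6,\mathbf E_7,\mathbf E_8$ have no geometric embedding in a mapping class group \cite{Wajnryb}. To our knowledge, no subexponential algorithm was known for them, or for $\mathbf F_4,\mathbf H_3,\mathbf H_4$. Hyperbolic substitutes for the curve and arc graphs were conjectured in \cite{CGGW,CWhyp}, and obtained for type $\mathbf B$ in \cite{CC}.

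The paper is arranged as follows. Section~\ref{S:known} collects known results. In Section~\ref{S:space} we construct the $\CAT(-1)$ space. This requires a $\CAT(0)$ property for branched covers of certain flat cones, of the kind conjectured by Allcock \cite{Allcock} and by Panov and Petrunin \cite{PP,PP2}. We prove it by closing up the cone angles through a family of contractions. Section~\ref{S:proj} defines projections to parabolic subgroups, modelled on the subsurface projections of Masur and Minsky \cite{MM}. Section~\ref{S:proof} contains the algorithms. The way we use the projections follows Osin's treatment of isolated components in relatively hyperbolic groups \cite{Osin}.

\begin{remark}{\rm
The group is fixed throughout. The degree of the polynomial depends on $A$, and the algorithms consult finite tables which depend on $A$. We prove that these tables exist, but we do not compute them, and we claim no bound that is uniform in the rank. The letter $C$ and the word ``bounded'' refer to constants independent of the input.}
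\end{remark}

\section{Known results}\label{S:known}

\subsection{Parabolic subgroups and retractions}

We write $|g|$ for word length, $\Delta$ for the Garside element, $\preccurlyeq$ for the prefix order and $\wedge$ for its meet. Normal forms and meets are computable in polynomial time, and the normal form of $g$ has length $O(|g|)$ \cite{Charney}. An element is {\it pure} if its image in $W$ is trivial. For $I\subset S$ let $A_I=\langle I\rangle$, with Garside element $\Delta_I$. A {\it parabolic subgroup} $uA_Iu^{-1}$, of {\it rank} $|I|$, is given to an algorithm as the pair $(u,I)$. By \cite{CGGW}, intersections of parabolic subgroups are parabolic, and every element lies in a smallest parabolic subgroup, its {\it parabolic closure}, which it shares with its nonzero powers.

Forgetting the walls that do not belong to $W_I$ gives a retraction of sets $\rho_I:A\to A_I$ \cite{GP,BP}. To compute $\rho_I(s_1^{e_1}\cdots s_l^{e_l})$, let $v_i$ be the shortest element of $W_Is_1\cdots s_{i-1}$. Replace the $i$-th letter by $t^{e_i}$ if $t=v_is_iv_i^{-1}$ belongs to $I$, and delete it otherwise. We call $r$ a {\it ribbon from $I$ to $I'$} if $r^{-1}Ir=I'\subset S$ and $\rho_I(r)=1$. The description of $\rho_I$ gives
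\begin{equation}\label{E:rho}
\begin{aligned}
\rho_I(ag)&=a\rho_I(g), &\qquad \rho_I(gs)&\in\rho_I(g)\,(I\cup\{1\}),\\
\rho_J\circ\rho_I&=\rho_J, & \rho_I(rg)&=r\rho_{I'}(g)r^{-1},
\end{aligned}
\end{equation}
for $a\in A_I$, $s\in S$, $J\subset I$ and $r$ a ribbon from $I$ to $I'$. So ribbons form a groupoid, and membership in $A_I$ is decidable in polynomial time.

\begin{lemma}[cf.~\cite{Paris,BP}]\label{L:ribbon}
If $gA_Jg^{-1}\subset A_I$, then $r=\rho_I(g)^{-1}g$ is a ribbon from a subset of $I$ to $J$.
\end{lemma}

\begin{proof}
For $s\in J$ we have $\rho_I(gs)=gsg^{-1}\rho_I(g)$, so $rsr^{-1}=\rho_I(g)^{-1}\rho_I(gs)\in I$. Moreover $\rho_I(r)=1$.
\end{proof}

Thus a parabolic subgroup contained in $A_I$ is effectively a parabolic subgroup of $A_I$, and it has smaller rank unless it equals $A_I$. Also, the normalizer of $A_I$ is the semidirect product of $A_I$ and the group of ribbons from $I$ to $I$.

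\subsection{Dunkl connections}

Let $W$ be irreducible, of rank $n$ and Coxeter number $h$. Let $V$ be its complexified reflection representation and $V^\circ$ the complement of the mirrors, so that $A=\pi_1(V^\circ/W)$. Choose a linear form $\alpha$ for each mirror, and let $\Pi_\alpha$ be the orthogonal projection with kernel $\ker\alpha$. Then $\sum\Pi_\alpha=h/2$. For tangent vectors at $z\in V^\circ$ and a parameter $\tau$, put
$$
u*v=\frac2h\sum_\alpha\frac{\alpha(u)}{\alpha(z)}\,\Pi_\alpha v,\qquad
\nabla_uv=\partial_uv-\tau\,u*v,\qquad \kappa=\frac{2\tau}{h}.
$$
The product $*$ is commutative, and its unit is the Euler field $E=z$.

\begin{theorem}[{\cite[\S\S2--3]{CHL}}]\label{T:CHL}
The connection $\nabla$ is flat and torsion free. If $n\geq2$, there are $\tau^+>1$ and $W$-invariant $\nabla$-parallel Hermitian forms $H_\tau$ on $V^\circ$, depending real-analytically on $\tau\in[0,\tau^+)$, such that $H_\tau$ is positive definite for $\tau<1$, positive semidefinite with kernel $\C E$ for $\tau=1$, and of signature $(n-1,1)$ with $H_\tau(E,E)<0$ for $\tau>1$.
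\end{theorem}

For $n=1$ and $\tau<1$ we take $H_\tau=|z|^{-2\kappa}|dz|^2$.

Let $0<\tau<1$. Locally $H(u,v)=\langle Uu,Uv\rangle$, where $U$ is a holomorphic matrix with $(\partial_uU)v=-\tau U(u*v)$. The map $w=Uz/(1-\tau)$ satisfies $dw=U\,dz$. So $H$ is a flat cone metric whose squared radius is $\Phi=|w|^2$, and for constant $u$
\begin{equation}\label{E:Phi}
\partial_u\bar\partial_u\Phi=H(u,u),\qquad \partial_u\Phi=\frac{H(u,E)}{1-\tau},\qquad
\partial_u^2\Phi=-\tau\,\partial_{u*u}\Phi .
\end{equation}
On a complex line that meets just one mirror at $x=0$, the theory of regular singular points lets us take
\begin{equation}\label{E:pole}
U=x^{-\kappa\Pi_\alpha}G(x),
\end{equation}
where $G$ is holomorphic, invertible and smooth in $\tau$, and $G(0)$ commutes with $\Pi_\alpha$.

The next lemma is also from \cite{CHL}. We recall the argument in the form we need.

\begin{lemma}\label{L:local}
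Let $z_0\neq0$ have stabilizer $W_1\times\dots\times W_k$, with $W_i$ irreducible, and let $V=L\oplus V_1\oplus\dots\oplus V_k$ be the corresponding decomposition. Suppose that $\tau\neq1$ and that $0<\tau_i=\kappa h_i/2<1$ for all $i$. Then, in equivariant holomorphic coordinates near $z_0$ which preserve the mirrors, $H$ is the orthogonal sum of a constant form $H_L$ on $L$ and positive multiples of the forms $H_{\tau_i}$ of the groups $W_i$. If $\tau>1$, then $H_L$ is negative on the $L$-component of $E$.
\end{lemma}

\begin{proof}
Move the origin to $z_0$. Let $R$ act as $0$ on $L$ and as $\tau_i$ on $V_i$, and let $U_0$ be a block diagonal parallel trivialization for the product connection. No two eigenvalues of $R$ differ by a nonzero integer. Solving along rays by power series and using flatness, we obtain a parallel trivialization $U_0G$ for $\nabla$, with $G=1+G_1+G_2+\cdots$ holomorphic. Comparing residues, $G$ commutes with $\Pi_\alpha$ along $\ker\alpha$. A primitive of the closed form $U_0G\,dz$ is $U_0\phi$, where $\phi=\sum_{j\ge 0}(j+1-R)^{-1}G_jz$. Let $\phi_0$ be the first term of this sum. The vector fields $-(1+t(G-1))^{-1}(\phi-\phi_0)$, $0\le t\le1$, are tangent to the mirrors, and their flow pulls $U_0\phi$ back to $U_0\phi_0$. This identifies the connections.

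The central loop in $V_i^\circ$ has holonomy a scalar $\neq1$ on $V_i$ and trivial on the other summands, so the summands are orthogonal. On $V_i^\circ$ a parallel endomorphism extends over the mirrors by \eqref{E:pole} and is homogeneous of degree $0$. So it is a constant commuting with all $\Pi_\alpha$, that is, a scalar. Hence the parallel form on $V_i$ is unique up to a factor. For $\tau<1$ the factors are clearly positive. For $\tau>1$, letting the $V_i$-components tend to $0$ in $H(E,E)<0$ shows that $H_L$ is not positive definite. So it contains the only negative direction, and the remaining claims follow.
\end{proof}

Note that $h_i<h$. For $0<\tau<1$ the completion of $(V^\circ,H)$ is a polyhedral cone homeomorphic to $V$ \cite{dBP,LP}. Its cone angles are $2\pi(1-\kappa)<2\pi$, so it has nonnegative curvature in the sense of Alexandrov \cite{BGP}.

\subsection{Short paths}

Our reference for $\CAT(\kappa)$ spaces is \cite{BH}. Let $Z$ be the completion of a Riemannian manifold $M$, and let $D\subset Z$ be a closed set such that $Z\setminus D$ is locally $\CAT(0)$. Let $m(x,y)$ be the infimum of the lengths of paths from $x$ to $y$ that meet $D$. A path from $x$ to $y$ is {\it short} if its length is less than $m(x,y)$. Two such paths are {\it equivalent} if they are homotopic, with fixed ends, through paths whose lengths are at most some number less than $m(x,y)$. The following is a version of Bowditch's theory of shrinkable loops \cite{Bowditch}; compare \cite[\S3]{Allcock}.

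\begin{lemma}\label{L:short}
\begin{enumerate}
\item[{\rm (a)}] Each equivalence class contains exactly one local geodesic, and each path in the class can be deformed to it without increasing its length.
\item[{\rm (b)}] If all short smooth paths in $M$ with the same ends are equivalent, then a short local geodesic of $Z$ is determined by its ends.
\item[{\rm (c)}] Let $g_t$, $0\leq t\leq1$, be a continuous family of metrics on $M$, giving pairs $(Z_t,D_t)$ as above. Let $\gamma_t,\gamma_t'$ be $C^1$-continuous families of paths in $M$ with common ends, for which $m$ is independent of $t$, and whose $g_t$-lengths are at most some $\ell<m$. Suppose that $g_t\leq(1+o(1))g_{t'}$ as $t'-t\to0^+$, uniformly in $t$ and on the region reached by short paths. If $\gamma_1,\gamma_1'$ are equivalent in $Z_1$, then $\gamma_0,\gamma_0'$ are equivalent in $Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
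(a) Follow the proof of the Cartan--Hadamard theorem \cite[II.4.3--4.5]{BH}. Given $\gamma$ of length $\ell<m$, continue the constant path to local geodesics $c_s$ from $x$ to $\gamma(s)$. The path $c_s\cdot\gamma|_{[s,1]}$ has length at most $\ell$, so it stays at distance at least $(m-\ell)/2$ from $D$. Therefore the continuation reaches $s=1$. By unique continuation, $c_1$ does not change under an equivalence, and $c_1=\gamma$ if $\gamma$ is a local geodesic.

(b) Approximate two distinct short local geodesics, uniformly and in length, by smooth paths in $M$ with common ends. By \cite[II.4.3]{BH} the local geodesics obtained from these paths are close to the original ones, and hence distinct.

(c) If the paths are equivalent at time $t'$, then by (a) they are homotopic in $Z_{t'}$ through paths of length at most $\ell$. If $t'-t$ is positive and less than a fixed constant, the image of this homotopy in $Z_t$, together with the small homotopies given by the two families, is an equivalence at time $t$. Finitely many steps lead from $1$ to $0$.
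\end{proof}

\section{A negatively curved space}\label{S:space}

In this section $W$ is irreducible of rank at least $2$, unless stated otherwise.

\subsection{An inequality}

\begin{proposition}\label{P:ineq}
If $0<\tau<1$, then $|H(u*u,E)|\leq H(u,u)$ for every tangent vector $u$.
\end{proposition}

\begin{proof}
By continuity we may assume that $u\in V^\circ$ and that the line $x\mapsto z+xu$ meets the mirrors at distinct points, which we call poles. Restrict everything to this line, and put $f=|Uu|^2=\Phi_{x\bar x}$. Near $\infty$, the matrix $x^\tau U$ is holomorphic and invertible. We claim that for every $a$ which is not a pole
\begin{equation}\label{E:frac}
\lim_{\eps\to0}\int_{|x-a|>\eps}\frac{f(x)-f(a)}{|x-a|^{4-2\tau}}\,d^2x\ \leq\ 0 .
\end{equation}

Put $t=1/(x-a)$ and $\tilde U=t^{-\tau}U$, which is holomorphic and invertible at $t=0$. Then $\omega=\tilde Uu\,dt$ is a holomorphic form with values in a flat unitary bundle on the $t$-plane minus the poles. By \eqref{E:pole} it is square integrable near the poles. Near $t=\infty$ we have $\omega=d\psi$, where $\psi=\sum_{j\ge0}\psi_jt^{1-\tau-j}$ and $(1-\tau)^2|\psi_0|^2=f(a)$. Take a cutoff function $\zeta$ supported near $\infty$ and equal to $1$ there. The form $\phi=\omega-d(\zeta\psi)$ is closed and square integrable. By Stokes' theorem, for large $R$,
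$$
q(\phi):=\|\phi^{1,0}\|^2-\|\phi^{0,1}\|^2
=\int_{|t|<R}f\,|t|^{-2\tau}d^2t-\pi\sum_{j\geq0}(1-\tau-j)|\psi_j|^2R^{2(1-\tau-j)} .
$$
The term $j=0$ subtracts $f(a)\int_{|t|<R}|t|^{-2\tau}d^2t$, and the other terms tend to $0$. So $q(\phi)$ is the left side of \eqref{E:frac}.

Now $\phi$ is the sum of an $L^2$ harmonic form and an $L^2$ limit of differentials of compactly supported sections. The second summand does not affect $q$. The $(1,0)$-part of the first is $\tilde Uv(t)\,dt$, with $v$ single valued and holomorphic. Since $\tilde U^{-1}$ is bounded near the poles, $v$ is square integrable there, so it is entire. Square integrability at $\infty$ gives $\int_{|t|>1}|v|^2|t|^{-2\tau}<\infty$, so $v=0$ because $\tau<1$. Hence $q(\phi)\leq0$, proving the claim.

The claim says that $(-\partial_x\partial_{\bar x})^{1-\tau}f\geq0$ away from the poles. Near a pole, $f$ is a smooth function plus a smooth multiple of $|x|^{-2\kappa}$. Since $\kappa<\tau$, this fractional Laplacian is integrable there, so it is a positive measure. As $f\geq0$ and $f\to0$ at $\infty$, the Riesz decomposition theorem \cite[Ch.~I]{Landkof} gives a positive measure $\nu$ with $f(x)=\int|x-a|^{-2\tau}d\nu(a)$. Put
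$$
T(x)=-\frac{\tau}{1-\tau}\int\frac{\bar x-\bar a}{x-a}\,|x-a|^{-2\tau}d\nu(a).
$$
By \eqref{E:pole}, $\Phi\in W^{2,1}_{\rm loc}(\C)$, so $T_{\bar x}=f_x=(\Phi_{xx})_{\bar x}$ as distributions on $\C$. Both $T$ and $\Phi_{xx}$ tend to $0$ at $\infty$, so they are equal. Hence $|\Phi_{xx}|\leq\frac{\tau}{1-\tau}f$, which by \eqref{E:Phi} is the statement.
\end{proof}

\subsection{The branched cones are $\CAT(0)$}

A dot denotes $d/d\tau$. Expand $H_\tau(E,E)=(1-\tau)\phi_1+(1-\tau)^2\phi_2+\cdots$. By \eqref{E:Phi}, $\phi_1$ is constant and $\partial\bar\partial\phi_2=H_1\neq0$. Since $H_\tau(E,E)$ changes sign at $\tau=1$, this forces $\phi_1>0$. In this subsection we multiply $H_\tau$ by $(1-\tau)/\phi_1$. Then $\Phi\to1$ and $H=O(1-\tau)$ on compact subsets of $V^\circ$ as $\tau\to1$.

\begin{lemma}\label{L:est}
Fix $\tau_0>0$. There are $C,\beta>0$ such that the following hold for $\tau_0\leq\tau<1$.
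\begin{enumerate}
\item[{\rm (a)}] On the unit sphere,
$\ -\frac{C}{1-\tau}H\leq\dot H\leq\big(C-\frac4h\log|\prod\alpha|-\frac1{1-\tau}\big)H$.
\item[{\rm (b)}] Any two unit vectors $z,z'\in V^\circ$ are joined, within $\frac12\leq|z|\leq2$, by a path of $H$-length at most $C\sqrt{1-\tau}\,|z-z'|^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Before rescaling, $CH_1-\dot H_1$ is positive definite on a given compact subset of $V^\circ$ for large $C$, because $\phi_1>0$. So on that set $\dot H\leq CH$, and $H$ is at least a constant times $1-\tau$. After rescaling, this gives (a) on compact subsets of $V^\circ$.

The eigenvalues of $\dot H$ relative to $H$ are those of $\Xi+\Xi^*$, where $\Xi=\dot UU^{-1}$ is holomorphic. So $-\lambda_{\min}$ and $\lambda_{\max}+\frac4h\log|\prod\alpha|$ are plurisubharmonic. On a generic line they are bounded above near the poles, since $\Xi=-\frac2h\Pi_\alpha\log x+O(1)$ by \eqref{E:pole}. Fix $v_0\in V^\circ$. For large $R$, the circles $\{z+xv_0:|x|=R\}$ with $|z|=1$ lie in one compact subset of $V^\circ$. The maximum principle finishes the proof.

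(b) We may assume that $|z-z'|$ is small. For any point $z$ near the unit sphere we can choose $v=e^{i\varphi}v_0$ so that $|\alpha(z+tv)|\geq(|\alpha(z)|+t)/C$ for all $\alpha$ and $t\geq0$. Then $\alpha(v)/\alpha(z+tv)$ differs from $t^{-1}1_{t>|\alpha(z)|}$ by a function of bounded $L^1$ norm. For $t$ below a small constant $t_0$, the mirrors with $|\alpha(z)|<t$ contain a common line, so the sum of their residues $\kappa\Pi_\alpha$ has norm at most $1-\beta:=\max h_i/h<1$, the maximum being over proper irreducible parabolic subgroups. The point $z+t_0v$ lies in a fixed compact subset of $V^\circ$. Gronwall's inequality now gives
$$
\|U(z)\|\leq C\sqrt{1-\tau}\,\big(\min_\alpha|\alpha(z)|\big)^{\beta-1}.
$$
Choose the same $v$ for $z$ and $z'$, move both points along $v$ for a large multiple of the time $|z-z'|$, and join the results by a segment. This path has the required length.
\end{proof}

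\begin{proposition}\label{P:cone}
For every irreducible $W$ and $0<\tau_0<1$, the completion $\widehat C$ of the universal cover of $(V^\circ,H_{\tau_0})$ is $\CAT(0)$.
\end{proposition}

\begin{proof}
In rank one, $\widehat C$ is the cone over a line. In higher rank we use induction. By Lemma~\ref{L:local}, and because parabolic subgroups embed, $\widehat C$ is locally $\CAT(0)$ away from its vertex for each $\tau\in(0,1)$.

Let $\Sigma$ be the unit sphere of $V^\circ$ and let $g_\tau$ be the metric of the link, so that the cone is $dr^2+r^2g_\tau$. It is the quotient of $H/\Phi$ by dilations. By Lemma~\ref{L:est}(b), the functions $\Phi$ are equicontinuous on $\Sigma$ and tend uniformly to $1$ as $\tau\to1$. With Lemma~\ref{L:est}(a), it follows that they are bounded below, and that
\begin{equation}\label{E:semi}
g_\tau\leq(1+o(1))\,g_{\tau'}\qquad\text{as }\tau'-\tau\to0^+,
\end{equation}
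uniformly on $\Sigma$ and on compact subintervals of $[\tau_0,1)$.

{\it Step 1: a contracting flow.} Consider the $W$-invariant time-dependent real vector field
$$
X=-\tfrac14\operatorname{grad}\dot\Phi-\frac{E}{2(1-\tau)^2}.
$$
Its first term is the one given by Moser's method for the K\"ahler forms. Differentiating $E\Phi=2(1-\tau)\Phi$ gives $\dot\Phi+X\Phi=0$. So $X$ carries the level sets $\Phi_\tau=1$ to one another, and induces a flow on $\Sigma$. Differentiating the last identity of \eqref{E:Phi} shows that the $(2,0)$-part of the covariant Hessian of $\dot\Phi$ is $-H(u*u,E)/(1-\tau)$. Its $(1,1)$-part is $\dot H$. Hence the derivative of $H(u,u)$ along the flow is
$$
\frac{\operatorname{Re}H(u*u,E)-H(u,u)}{1-\tau}.
$$
By Proposition~\ref{P:ineq}, the length $\ell(\tau)$ of a tangent vector carried by the flow is nonincreasing, while $\ell(\tau)/(1-\tau)$ is nondecreasing.

{\it Step 2: the flow avoids the mirrors.} The completion of $(V_i^\circ,H_{\tau_i})$ contains no line, since otherwise the splitting theorem would give a vector fixed by the holonomy. The same holds for $V$. By Lemma~\ref{L:local}, a shortest path in the completion of $V^\circ$ therefore cannot pass through a singular point without staying in the singular set. So any two points of $\Sigma$ are joined by a shortest path inside $\Sigma$.

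Let $z(\tau)$ be a flow line and $s$ a reflection, and put $F(\tau)=d_\tau(z(\tau),sz(\tau))/(1-\tau)$. Flowing a shortest path backwards shows that $F(\tau')\leq F(\tau)$ for $\tau'$ slightly less than $\tau$. By \eqref{E:semi}, $F$ is lower semicontinuous from the right. These two facts give $F(\tau_0)\leq F(\tau)$: the infimum of the $\tau'\le\tau$ with $F(\tau')\leq F(\tau)$ is attained, and it cannot exceed $\tau_0$. By Lemma~\ref{L:est}(b),
\begin{equation}\label{E:avoid}
|\alpha(z(\tau))|\geq(1-\tau)^C/C\qquad\text{for all }\alpha,
\end{equation}
uniformly for $z(\tau_0)$ in a compact set. In particular the flow exists on $[\tau_0,1)$.

{\it Step 3: collapse.} Let $D$ be the vertex, so that $m(x,y)=r(x)+r(y)$. Take two short smooth paths in $\R_+\times\widetilde\Sigma$ with the same ends. Keep their radial coordinates and move their angular coordinates by the flow until a time $\tau_1$ close to $1$. Their lengths do not increase. After $\tau_1$, keep the paths still. By \eqref{E:avoid} and Lemma~\ref{L:est}(a), $\dot H\leq0$ at the corresponding points of $\Sigma$ for all $\tau\geq\tau_1$, and $\Phi$ is uniformly close to $1$. So the paths remain uniformly short. Since $g_\tau\to0$ on compact sets and $\widetilde\Sigma$ is simply connected, they are equivalent for some $\tau_2<1$: use any smooth homotopy of the angular coordinates, and interpolate the radial ones linearly. By \eqref{E:semi} and Lemma~\ref{L:short}(c), they are equivalent for $\tau_0$.

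By Lemma~\ref{L:short}(b), geodesics of length less than $\pi$ in the link of $\widehat C$ are unique. This link is a spherical complex with finitely many shapes, so it is $\CAT(1)$ by \cite[II.5.4]{BH}.
\end{proof}

\subsection{The space $Y$}

Let $C'$ be a product of cones as in Proposition~\ref{P:cone}. Let $B$ be the space of negative lines in $\C^{d,1}\times C'$, with its completed complex hyperbolic metric, and let $D\subset B$ be the space of negative lines in $\C^{d,1}$. Isometries of $B$ act transitively on $D$. In polar coordinates about any point of $D$, the space $B$ is the cone $\C^d\times C'$ with the metric $b_1$, where
$$
b_t=dr^2+t^{-2}\sinh^2(tr)\,g+t^{-2}\sinh^4(tr)\,\vartheta^2 .
$$
Here $g$ is the metric of the link and $\vartheta$ is the unit form dual to the rotation field. The metrics $b_t$ increase with $t$, they are homothetic for $t>0$, and $b_0$ is the flat $\CAT(0)$ metric.

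\begin{lemma}\label{L:ball}
The space $B$ is $\CAT(-1)$.
\end{lemma}

\begin{proof}
The outline is that of Allcock's extension theorem \cite{Allcock}. By Lemma~\ref{L:local} and induction on $\dim C'$, the complement of $D$ is locally $\CAT(-1)$.

Given $x,y\notin D$, take as origin a point of $D$ minimizing the sum of the distances to $x$ and $y$. The $\C^d$-components of the unit directions to $x$ and $y$ are then opposite. So $m(x,y)=r(x)+r(y)$ for $b_0$, and hence for all $b_t$. Lemma~\ref{L:short}, applied to the family $b_{1-t}$, shows that short local geodesics in $B$ are unique, and therefore minimizing. If no short path joins $x$ to $y$, the radial path through the origin is minimizing. Its two directions are then at distance at least $\pi$ in the link, so it is the only $b_0$-geodesic, and hence the only $b_1$-geodesic. Thus $B$ is geodesic, and geodesics that avoid $D$ are short.

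Let $\gamma$ be a unit speed geodesic, $p$ a point, and $u=\cosh d(p,\gamma)$. By the maximum principle it suffices to prove, for each $t_0$ and all small $t$, that
\begin{equation}\label{E:mid}
u(t_0+t)+u(t_0-t)\geq2\cosh t\;u(t_0).
\end{equation}
Equivalently, the two hyperbolic comparison angles at $q=\gamma(t_0)$ have sum at least $\pi$. There are four cases.

If $q\in D$, take $q$ as origin. Since $b_1\geq dr^2+\sinh^2r\,g$, comparison angles at $q$ are at least the distances in the link, truncated at $\pi$. This gives \eqref{E:mid}.

If $p\in D$, take $p$ as origin and replace $r$ by $r-\eps\varphi\sinh r$ along $\gamma$, where $\varphi\geq0$ is a test function. Angular lengths shrink at least in proportion to $\sinh r$. So, computing on smooth approximations of $\gamma$, the energy drops by at least $2\eps\int(\varphi'u'+\varphi u)-O(\eps^2)$. As $\gamma$ is minimizing, $u''\geq u$ in the sense of distributions, which gives \eqref{E:mid}.

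If $[p,q]$ avoids $D$, the local geodesics near it are short, so they are geodesics, and Alexandrov's patchwork \cite[II.4.9]{BH} gives \eqref{E:mid}.

Finally, suppose that $o\in D$ is interior to $[p,q]$, and let $c=\gamma(t_0\pm t)$. As in the first case, $\tilde\angle_o(p,c)+\tilde\angle_o(q,c)\geq\pi$. By Alexandrov's lemma $\tilde\angle_q(p,c)\geq\tilde\angle_q(o,c)$, and we conclude by the second case applied to $o$.
\end{proof}

Fix $\tau\in(1,\tau^+)$ so close to $1$ that all the $\tau_i$ of Lemma~\ref{L:local} are less than $1$. Then $H_\tau$ induces a complex hyperbolic metric on $\mathbb P(V^\circ)$. Let $Y$ be the completion of its universal cover. The group $A$ and the automorphisms of its diagram act on $Y$ by isometries. The element $\Delta^2$, which is a full turn of the scalar action on $V^\circ$, acts trivially. For $y\in Y$, the local fundamental group of $V^\circ/W$ at $y$ is a proper parabolic subgroup $Q_y$. It fixes $y$, and every proper parabolic subgroup arises in this way. We call $y$ {\it regular} if $Q_y=1$.

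A {\it net} is a finite union of $A$-orbits in $Y$. A {\it net graph} is an $A$-invariant graph whose vertex set is a net and which has finitely many orbits of edges. The length of an edge is the distance between its ends.

\begin{proposition}\label{P:Y}
The space $Y$ is $\CAT(-1)$, the action is cocompact, and the following hold.
\begin{enumerate}
\item[{\rm (Y1)}] Every pure element fixing $y$ lies in $Q_y\langle\Delta^2\rangle$.
\item[{\rm (Y2)}] For each $y$ and all small $\delta_y>0$, the ball $B(y,10\delta_y)$ contains no other point of $Ay$, and $Q_{y'}\subset Q_y$ for all $y'$ in it.
\item[{\rm (Y3)}] There is a homogeneous quasimorphism $\chi:A\to\R$ which vanishes on proper parabolic subgroups and has $\chi(\Delta^2)=1$.
\item[{\rm (Y4)}] For each proper parabolic subgroup $P$, the set $F_P=\{y:P\subset Q_y\}$ is closed and convex.
\item[{\rm (Y5)}] Given a net and $R,\eps>0$, there is a net graph in which any two points $a,b$ of the net with $d(a,b)\leq R$ are joined by a path with boundedly many edges, each of length at most $\eps$, and of total length at most $d(a,b)+\eps$.
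\end{enumerate}
\end{proposition}

\begin{proof}
Proper parabolic subgroups meet $\langle\Delta^2\rangle$ trivially, so local fundamental groups embed in $\pi_1\mathbb P(V^\circ)$. By Lemma~\ref{L:local}, $Y$ is locally isometric to spaces $B$ as above. It is simply connected, because loops can be pushed into the regular part. So it is $\CAT(-1)$ by Lemma~\ref{L:ball} and the Cartan--Hadamard theorem. Cocompactness and (Y2) follow from the local models and the compactness of $\mathbb P(V)$. A pure element fixing $y$ acts on the scalar orbit above $y$ by a whole number of turns, which gives (Y1).

For (Y3), note that the developing map $w$ of $\widetilde{V^\circ}$ takes values in the negative vectors of $\C^{n-1,1}$. Let $\sigma(a,b)$ be the continuous argument of $-\langle w(a),w(b)\rangle$ that vanishes on the diagonal. It is $A$-invariant. The sum $\sigma(a,b)+\sigma(b,c)+\sigma(c,a)$ is Cartan's angular invariant, which lies in $[-\pi/2,\pi/2]$. So $g\mapsto\sigma(ga,a)$ is a quasimorphism. It is bounded on $Q_y$, as one sees by taking $a$ near $y$, and its value on $\Delta^{2j}$ is $\pm2\pi(1-\tau)j$. Homogenize and rescale it.

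By (Y1) and (Y3), a pure element of $P$ fixes $y$ exactly when it lies in $Q_y$. Since an element and its powers have the same parabolic closure, $F_P$ is the fixed set of the pure elements of $P$. This gives (Y4).

For (Y5), cover $Y$ by finitely many orbits of balls, each equivariantly almost isometric to a ball in a flat cone $\C^d\times C'$. Cut $[a,b]$ into boundedly many pieces, each well inside such a ball, and replace each piece by a flat geodesic. This crosses boundedly many cells of a fixed fine invariant triangulation \cite[I.7.28--7.30]{BH}. Move its ends and its crossing points to nearby points of a net, within the same open cells. Consecutive points then lie in a common closed cell, so finitely many orbits of edges occur. To join the pieces to each other and to $a,b$, fix beforehand a cover by finitely many orbits of much smaller balls $B(p,\delta_p)$ as in (Y2), and join the two nearby points to a center $p$ within $2\delta_p$ of both. A given point is that close to only finitely many centers, so this adds finitely many orbits of edges.
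\end{proof}

We fix a net whose balls $B(p,\delta_p)$, with $\delta_p<1$ as in (Y2) and constant on orbits, cover $Y$. Its points are called {\it centers}. We also fix a regular point $o$ invariant under diagram automorphisms, a regular path from $o$ to $so$ for each $s\in S$, and for each $I\subsetneq S$ a point $p_I$ with $Q_{p_I}=A_I$, together with a path $c_I$ from $o$ to $p_I$ which is regular except at its end. All these paths have finite length. By (Y2) we can choose $0<\eta\leq\min\delta_p$ so that, for $P\neq1$, the regular paths stay farther than $\eta$ from $F_P$, and so does $c_I$ unless $P\subset A_I$.

We will use three standard facts about $\CAT(-1)$ spaces.
\begin{enumerate}
\item[(C1)] The retraction onto the $\eta$-neighborhood of a closed convex set $F$ is $1$-Lipschitz. It sends a geodesic which stays at distance at least $T\geq\eta$ from $F$ to a path of length at most $C(\eta)e^{-T}$.
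\item[(C2)] Geodesics which run at bounded distance from each other are $\eps$-close, except within a bounded distance, depending on $\eps$, of the ends of that stretch. No exception is needed at a common endpoint.
\item[(C3)] A path from $a$ to $b$ whose length is close to $d(a,b)$ is pointwise close to $[a,b]$.
\end{enumerate}

\section{Projections to parabolic subgroups}\label{S:proj}

Now $A$ may be reducible, and $P$ denotes a nontrivial irreducible parabolic subgroup. For $a\in A_J$, let $|a|_J$ be its length with respect to the generating set $J^{\pm1}\cup\bigcup_{I\subsetneq J}A_I$. Let $\St(P)$ be the set of $u$ such that $u^{-1}Pu$ is some $A_J$. For $u,v\in\St(P)$ with $u^{-1}Pu=A_J$, put
$$
\langle u,v\rangle=\rho_J(u^{-1}v),\qquad d_P(u,v)=|\langle u,v\rangle|_J .
$$
By Lemma~\ref{L:ribbon}, $u^{-1}v=\langle u,v\rangle r$ for a ribbon $r$. By \eqref{E:rho},
\begin{equation}\label{E:cocycle}
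\langle u,w\rangle=\langle u,v\rangle\cdot r\langle v,w\rangle r^{-1}.
\end{equation}
Since $r$ induces an isomorphism of diagrams, $d_P$ is a pseudometric. Note that $\langle u,u\Delta^{2j}\rangle=\Delta_J^{2j}$. We write $u\approx v$ if $d_P(u,v)$ is bounded independently of $P$ and of the elements involved.

We shall define maps $\pi_P:A\to\St(P)$ with $\pi_P(g)=g\,\pi_{g^{-1}Pg}(1)$, by induction on $|S|$. When $P\subset gA_Ig^{-1}$, we write $\pi^I_P(g)$ for $g$ times the value of $\pi_{g^{-1}Pg}(1)$ in the group $A_I$.

\begin{proposition}\label{P:proj}
The maps $\pi_P$ can be chosen so that:
\begin{enumerate}
\item[{\rm (P1)}] $\pi_P(g)\approx\pi_P^I(g)$ if $P\subset gA_Ig^{-1}$, and $\pi_P(g)\approx g$ if $g\in\St(P)$.
\item[{\rm (P2)}] $\pi_P(gb)\approx\pi_P(g)$ if $b\in S$, or if $b\in A_I$ and $P\not\subset gA_Ig^{-1}$.
\item[{\rm (P3)}] Isomorphisms of diagrams commute with the maps $\pi_P$, up to $\approx$.
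\end{enumerate}
\end{proposition}

Assume this in smaller rank. We first compare two cosets.

\begin{lemma}\label{L:bridge}
Let $I,I'\subsetneq S$ and $R=fA_If^{-1}\cap f'A_{I'}f'^{-1}$. From $f,f'$ and $R$ one can compute in polynomial time $e\in fA_I$ and $e'\in f'A_{I'}$ such that $\pi_P^I(e)\approx\pi_P^{I'}(e')$ for all $P\subset R$. If $|f^{-1}f'|$ is bounded, then $\pi_P^I(f)\approx\pi_P^{I'}(f')$ for all $P\subset R$.
\end{lemma}

\begin{proof}
Let $u^{-1}Ru$ be standard. Put $e'=f'\rho_{I'}(f'^{-1}u)$ and $e=f\rho_I(f^{-1}e')$. By Lemma~\ref{L:ribbon}, $R=eA_Ke^{-1}=e'A_{K'}e'^{-1}$ with $K\subset I$ and $K'\subset I'$, and $r=e^{-1}e'$ is a ribbon from $K$ to $K'$. By (P1) and (P3) in smaller rank,
$$
\pi^I_P(e)\approx\pi_P^K(e),\qquad \pi_P^{I'}(e')\approx\pi_P^{K'}(e')\approx\pi_P^K(e)\,r .
$$
The right-hand sides are at $d_P$-distance $0$, since $\rho_J(r)=1$ for $J\subset K$. For the last claim we may take $f=1$. There are then finitely many cases, so $f^{-1}e$ and $f'^{-1}e'$ are bounded, and (P2) applies.
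\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:proj}]
If $P=A$, take the identity. If $S$ is reducible, take $\pi_P=\pi_P^{S_1}$, where $S_1$ is the component with $P\subset A_{S_1}$. The properties are immediate in these cases. So let $A$ be irreducible and $P$ proper.

Consider any net. For each orbit representative $z$, fix a center $p$ with $z\in B(p,\delta_p)$, and write $Q_p=fA_If^{-1}$. If $0<d(gz,F_P)<2\eta$, then $P\subset Q_{gp}$ by (Y2), and we put
$$
\lambda(g,z)=\pi_P^I(gf).
$$
By Lemma~\ref{L:bridge}, $\lambda(g,z)\approx\lambda(g',z')$ whenever both are defined and $|g^{-1}g'|$ is bounded. For $q\in Q_z$ we have $\lambda(gq,z)\approx\lambda(g,z)$ by (P2) in $A_I$, because $Q_z\subset Q_p$ and $P\not\subset Q_{gz}$. Each of these two moves changes $\chi(g)$ by a bounded amount. Also $\lambda(g\Delta^2,z)=\lambda(g,z)\Delta^2$. By (Y1), crossing an edge of a net graph takes boundedly many such moves, up to a power of $\Delta^2$. We deduce the following.
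\begin{quote}
$(*)$ Suppose that $gz$ and $g'z'$ lie within $\eta/10$ of the ends of a path of bounded length in the level set $d(\cdot,F_P)=\eta$. Then $\lambda(g',z')\approx\lambda(g,z)\Delta^{2j}$, where $j=\chi(g')-\chi(g)+O(1)$.
\end{quote}
Indeed, by (Y5) we can follow the path by boundedly many edges of a fixed net graph, with all vertices at distance between $\eta/2$ and $3\eta/2$ from $F_P$.

Fix an $\eta/10$-dense net. Retract $o$ onto the $\eta$-neighborhood of $F_P$, choose a net point $gz$ within $\eta/10$ of the result, with $0\leq\chi(g)<1$, and define $\pi_P(1)=\lambda(g,z)$. By $(*)$ the choices matter only up to $\approx$, and this gives (P3).

In (P2), the points $go$ and $gbo$ are joined by a path of bounded length outside the $\eta$-neighborhood of $F_P$. For $b\in A_I$ we use $gc_I\cup gbc_I$. Retract this path and apply $(*)$.

In (P1), with $I\neq S$, follow $gc_I$ until it first comes within $\eta$ of $F_P$. That point is within $\eta/10$ of $gz$, for some $z$ in a fixed finite subset of $c_I$. Retracting the path, $(*)$ gives $\pi_P(g)\approx\lambda(g,z)$, and $\lambda(g,z)\approx\pi_P^I(g)$ by Lemma~\ref{L:bridge}. If $P=gA_Ig^{-1}$, then $\pi_P^I(g)=g$.
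\end{proof}

By an {\it equation} we mean a relation $w_1\cdots w_m=1$ in which each $w_i$ is either a constant in $A$ or an unknown ranging over some $A_{J_i}$, $J_i\subsetneq S$. Each unknown occurs once. By splitting the unknowns we may assume that the $J_i$ are irreducible. In a solution, the {\it domain} of the unknown $w_i$ is $(w_1\cdots w_{i-1})A_{J_i}(w_1\cdots w_{i-1})^{-1}$.

If two unknowns have the same domain, then either of them can be {\it absorbed} by the other. Indeed, in a subword $a\,w\,a'$ with $w^{-1}A_Jw=A_{J'}$, we can replace $a$ by $1$ and $a'$ by $w^{-1}aw\,a'$, and symmetrically.

\begin{lemma}\label{L:size}
If an equation has a solution, then it has one whose length is polynomial in $m$ plus the total length of the constants. The polynomial depends only on $A$.
\end{lemma}

\begin{proof}
Split the constants into letters, and let $N$ be the number of factors. Absorb and delete unknowns until all domains are distinct. Let $a\in A_J$ be the value of an unknown of maximal rank. Its domain $P$ lies in no other domain. Apply $\pi_P$ to the partial products. By (P2), every other factor moves the projection a bounded distance, so $|a|_J=O(N)$ by (P1).

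We can therefore replace each unknown of maximal rank by $O(N)$ letters and unknowns of smaller rank, all in its own group $A_J$. The new equation has $O(N^2)$ factors and is solvable, and each of its solutions gives a solution of the old one. After at most $|S|$ rounds, only letters remain.
\end{proof}

A {\it list} for $k\in A$ is a finite set $\mathcal L(k)\subset A$ with the following property. For every $P$, the element $\langle\pi_P(1),\pi_P(k)\rangle\in A_J$ is a product of boundedly many elements of $\mathcal L(k)\cap A_J$, letters of $J^{\pm1}$, and elements of groups $A_I$ with $I\subsetneq J$. The same then holds for $\langle\pi_P(g),\pi_P(gk)\rangle$. We always close lists under inversion and under isomorphisms between subdiagrams. By (P1) and (P2), a list for $k$ in $A_I$ is also a list in $A$.

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

The first three subsections prove the following statement by induction on $|S|$.

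\begin{proposition}\label{P:lists}
Lists and intersections of two parabolic subgroups can be computed in polynomial time. For each fixed $m$, equations with $m$ factors can be solved in polynomial time.
\end{proposition}

The first sentence is clear in rank one, and it passes to direct products. We assume it for all $I\subsetneq S$.

\subsection{Solving equations}

\noindent{\bf Algorithm A.}

Input: An equation with $m$ factors.

Output: A solution, or `Fail' if there is none.
\begin{enumerate}
\item Make the unknowns irreducible. If there are none, solve the word problem.
\item Choose an unknown $u\in A_J$ of maximal rank. Compute lists for the constants.
\item Substitute for $u$, in all possible ways, a product of at most $Cm$ factors. Each factor is a letter of $J^{\pm1}$, an element of $A_J$ from one of the lists, or a new unknown in some $A_I$, $I\subsetneq J$. Apply the algorithm to each resulting equation.
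\end{enumerate}

\begin{proposition}\label{P:A}
Let $m$ be fixed. If lists for the constants can be computed in polynomial time, then Algorithm A solves the equation in polynomial time. In particular this holds if the constants lie in subgroups $A_I$, $I\subsetneq S$.
\end{proposition}

\begin{proof}
Suppose that there is a solution, and let $P$ be the domain of $u$. If $P$ is the domain of another unknown, there is a solution with $u=1$, which is the empty product in step 3. Otherwise $P$ lies in no other domain. Apply $\pi_P$ to the partial products and use \eqref{E:cocycle} around the relation. By (P1), (P2) and the definition of a list, $u$ has the form in step 3. Conversely, a solution of a new equation gives one of the old equation.

Each call replaces an unknown by boundedly many of smaller rank. So the depth of the recursion and the number of factors are bounded in terms of the initial $m$. The new constants lie in proper subgroups $A_J$, where lists are computable by induction. Each call makes polynomially many calls, of polynomial size.
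\end{proof}

\subsection{Following geodesics}

Let $A$ be irreducible of rank at least $2$. A vertex or an edge of a net graph is stored as $g\cdot e$, where $e$ is one of finitely many representatives. Its {\it size} is the least possible $|g|$. By (Y1) and (Y3), the stabilizer of $e$ contains $R\langle\Delta^2\rangle$ with finite index, where $R=fA_If^{-1}$ is the intersection of the groups $Q_y$ of the vertices of $e$. This has three consequences.

First, equality of vertices is decidable in polynomial time, since $\chi$ bounds the powers of $\Delta^2$ to be tried.

Second, we can {\it shorten} $g$ to a length linear in the size. Indeed, $gf\rho_I((gf)^{-1})f^{-1}$ lies in $gR$, depends only on $gR$, and has length at most $2|g|+C$. We compute this element for all $g\Delta^{2j}$ with $|j|\leq C|g|+C$, and keep the shortest normal form.

Third, if $g_ie_i$ are the successive edges of a path, then $g_i^{-1}g_{i+1}$ lies in one of finitely many sets $cA_Ic'\langle\Delta^2\rangle$. The same holds at the two ends. The sequence of the $e_i$ and of these sets is the {\it type} of the path, and it determines the length. Paths of a given type from $ga$ to $g'b$ correspond to solutions of
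\begin{equation}\label{E:type}
g^{-1}g'=\Delta^{2j}\prod_{i=1}^m c_iu_ic_i',\qquad u_i\in A_{I_i},
\end{equation}
where $j=\chi(g^{-1}g')+O(m)$.

Fix a net $\mathcal N$. Let $\mathcal G$ be the graph which joins two centers $p,p'$ when $B(p,3\delta_p)$ meets $B(p',3\delta_{p'})$, and joins $a\in\mathcal N$ to $p$ when $a\in B(p,3\delta_p)$. By (Y2), a compact set meets finitely many of these balls. So $\mathcal G$ is a net graph, and it is quasi-isometric to $Y$.

The next lemma is what prevents the lengths of words from growing during the computation.

\begin{lemma}\label{L:centers}
Let $a,b\in\mathcal N$ have size at most $l$. If a point $y\in[a,b]$ lies in $B(p,3\delta_p)\cap B(p',3\delta_{p'})$, then the edge $(p,p')$ has size polynomial in $l$.
\end{lemma}

\begin{proof}
A shortest edge path in $\mathcal G$ from $a$ to $b$ has $O(l+1)$ edges. By Lemma~\ref{L:size} and \eqref{E:type}, there is one of the same type whose vertices have polynomial size. It is a uniform quasigeodesic in $Y$. By (C2) it has two vertices $a',b'$, at bounded distance from each other, such that $y$ is within $\eta/10$ of $[a',b']$.

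Join $a'$ to $b'$ by a path as in (Y5), with $\eps$ a small constant. By (C3), it has a vertex $gz$ within $\eta$ of $y$. By Lemma~\ref{L:size}, there is a path of the same type from $a'$ to $b'$ whose corresponding vertex is $g'z$, with $|g'|$ polynomial. By (C3) again, $d(gz,g'z)<\eta$. So $g'g^{-1}$ moves $p$ by less than $10\delta_p$, and therefore fixes it. It fixes $p'$ for the same reason. Thus $(p,p')=g'(g^{-1}p,g^{-1}p')$, and $g^{-1}p$, $g^{-1}p'$ belong to the finite set of centers $p''$ within $4\delta_{p''}$ of $z$.
\end{proof}

In the next algorithm, $0<\eps<\eta/10$ is a fixed constant. After a translation we may assume that the endpoints are $a$ and $b=s_1\cdots s_lb_0$, where $a,b_0$ are representatives and $s_t\in S^{\pm1}$. Put $b_t=s_1\cdots s_tb_0$.

\medskip
\noindent{\bf Algorithm B.}

Input: Points $a,b\in\mathcal N$.

Output: A finite subset of a fixed net, at Hausdorff distance at most $\eps$ from $[a,b]$, and a path in $\mathcal G$ from $a$ to $b$ whose inner vertices are centers $p$ with $d(p,[a,b])<3\delta_p$.

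Start with the output for $[a,b_0]$, taken from a table. For $t=1,\dots,l$ do the following.
\begin{enumerate}
\item Extend the current path to $b_t$, by a translate of a fixed path from $b_0$ to $s_tb_0$.
\item For each subpath with at most $R_2$ edges, use Algorithm A to find a path of least length between its ends, among the finitely many types provided by (Y5).
\item Discard the vertices of these new paths which lie within $R_1$ of an end other than $a$ or $b_t$. Let $Z$ be the set of remaining vertices, together with $a$ and $b_t$.
\item Form all edges $(p,p')$ such that $B(p,2\delta_p)\cap B(p',2\delta_{p'})$ meets $Z$, and shorten their representatives. Join $a$ and $b_t$ to the centers $p$ within $2\delta_p$ of them.
\item Replace the current path by a path from $a$ to $b_t$ with the fewest edges in this finite graph.
\end{enumerate}
Return the last set $Z$ and the last path.

\begin{proposition}\label{P:B}
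For suitable constants $R_1,R_2$ and a suitable precision in {\rm (Y5)}, Algorithm B is correct and runs in polynomial time.
\end{proposition}

\begin{proof}
Suppose that $Z$ is within Hausdorff distance $\eps$ of $[a,b_t]$. Each point of $Z$ lies in some $B(p,\delta_p)$, and then the points of $Z$ within $\eta$ of it lie in $B(p,2\delta_p)$. So distances in the graph of step 4 are comparable to distances in $Y$, with constants that depend only on the centers and on $\eta$. The path of step 5 is therefore a quasigeodesic with such constants, and it remains a uniform quasigeodesic after the next step 1. Choose $R_1$ and then $R_2$ by (C2), and the precision by (C3). Then the next set $Z$ is within Hausdorff distance $\eps$ of $[a,b_{t+1}]$. Correctness follows by induction.

In step 2, the known subpath lets us write the left side of \eqref{E:type}, up to a power of $\Delta^2$, as a product of boundedly many letters and elements of proper subgroups $A_I$. Once that power is dropped, $j$ is bounded by (Y3). So Proposition~\ref{P:A} applies. The centers in step 4 are translates of centers from a finite table. Thus each round takes time polynomial in the length of the stored path. By Lemma~\ref{L:centers}, the path stored at the end of a round has $O(l)$ edges whose representatives have length bounded by one fixed polynomial in $l$.
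\end{proof}

\subsection{Intersections and lists}

\begin{proof}[Proof of Proposition~\ref{P:lists}]
By Proposition~\ref{P:A} it remains to compute intersections and lists, for $A$ irreducible of rank at least $2$.

Write two proper parabolic subgroups as $Q_a$ and $Q_b$, with $a,b$ translates of points $p_I$. Let $a=q_0,\dots,q_N=b$ be the path given by Algorithm B. By (Y4) and (Y2), $Q_a\cap Q_b$ lies in every $Q_{q_i}$. So it equals $R_N$, where $R_i=Q_{q_0}\cap\dots\cap Q_{q_i}$. If $R_i\subset Q_{q_{i+1}}$, which we test on generators, we keep the same description for $R_{i+1}$. Otherwise
$$
R_{i+1}=R_i\cap\big(Q_{q_i}\cap Q_{q_{i+1}}\big).
$$
The group in brackets is read from the stored edge, and the intersection is computed inside $Q_{q_i}$ by induction. This second case lowers the rank, so it occurs at most $|S|$ times. Hence the total time is polynomial.

To find a list for $k$, apply Algorithm B to $[o,ko]$, obtaining points $g_iz_i$. As in the definition of $\lambda$, each determines a coset $f_iA_{I_i}$, with $\lambda(g_i,z_i)=\pi_P^{I_i}(f_i)$ whenever $\lambda$ is defined. For each pair $i,i'$, compute $e,e'$ by Lemma~\ref{L:bridge}, and lists for $f_i^{-1}e\in A_{I_i}$ and $e'^{-1}f_{i'}\in A_{I_{i'}}$ by induction. Let $\mathcal L(k)$ consist of these lists, the element $k$, and all $\Delta_J^{2j}$ with $|j|\leq C(1+|k|+\max|g_i|)$.

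We check that this is a list. For $P=A$ we use $k$. Let $P$ be proper. If $[o,ko]$ stays at distance at least $\eta$ from $F_P$, then $\pi_P(k)\approx\pi_P(1)\Delta^{2j}$ by (C1) and $(*)$. Otherwise let $g_iz_i$ and $g_{i'}z_{i'}$ be $\eps$-close to the first and last points of $[o,ko]$ at distance $\eta$ from $F_P$. Applying (C1) and $(*)$ to the initial and final segments gives
$$
\pi_P(1)\approx\pi_P^{I_i}(f_i)\Delta^{2j},\qquad \pi_P(k)\approx\pi_P^{I_{i'}}(f_{i'})\Delta^{2j'} .
$$
In all cases the exponents lie in the stated range. Since $\pi_P^{I_i}(e)\approx\pi_P^{I_{i'}}(e')$, formula \eqref{E:cocycle} expresses $\langle\pi_P(1),\pi_P(k)\rangle$ as required.
\end{proof}

\subsection{Fixed points and axes}

Let $A$ be irreducible of rank at least $2$. By (Y2), if $x$ moves a point of $B(p,\delta_p)$ by less than $\eta$, then $x$ fixes the center $p$. Therefore either $x$ fixes a center, or it has translation length at least $\eta$ and a unique axis.

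\medskip
\noindent{\bf Algorithm C.}

Input: An element $x\in A$.

Output: A center fixed by $x$ or, if there is none, a finite set $\mathcal V(x)$ of centers.
\begin{enumerate}
\item Start with $Z=\{o\}$. Repeat $N_1$ times: for each $z\in Z$, add to $Z$ the points which Algorithm B gives for $[z,xz]$.
\item If $x$ fixes a center $p$ such that $B(p,\delta_p)$ meets $Z$, return $p$.
\item Apply Algorithm B to $[x^{-N_2}o,x^{N_2}o]$. Return the set $\mathcal V(x)$ of centers $p$ within $2\delta_p$ of one of the resulting points.
\end{enumerate}

\begin{proposition}\label{P:C}
For suitable constants $N_1,N_2,\eps$, Algorithm C runs in polynomial time and finds a fixed center if there is one. If there is none and $g^{-1}xg=y$, then $x^igp'=p$ for some $i\in\mathbb Z$, $p\in\mathcal V(x)$ and $p'\in\mathcal V(y)$.
\end{proposition}

\begin{proof}
There are boundedly many rounds, so only finitely many nets occur and the time is polynomial.

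Suppose that the fixed set $F$ of $x$ is nonempty. Points at distance $1$ from $F$ are moved by at least $\eta$, and the retraction onto the $1$-neighborhood of $F$ commutes with $x$. So by (C1), $[o,xo]$ passes within a bounded distance $T$ of $F$. If $d(z,xz)\geq\eta$, the midpoint $z'$ of $[z,xz]$ satisfies
$$
d(z',F)^2\leq d(z,F)^2-\eta^2/4 .
$$
Hence, if $\eps$ is small compared with $\eta^2/(T+1)$, a bounded number of rounds produces a point moved by less than $\eta$. Step 2 then succeeds.

Suppose that $x$ has an axis. Its translation length is at least $\eta$. So for a large constant $N_2$, the segment in step 3 passes within $\eps$ of every point of the fundamental segment of the axis which starts at the projection of $o$. The same holds for $y$. Let $t$ be the projection of $o$ to the axis of $y$, and let $t\in B(p',\delta_{p'})$. Then $p'\in\mathcal V(y)$. Some $x^igt$ lies in the fundamental segment for $x$, and then $x^igp'\in\mathcal V(x)$.
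\end{proof}

\begin{proposition}\label{P:closure}
Parabolic closures can be computed in polynomial time in every Artin--Tits group of spherical type.
\end{proposition}

\begin{proof}
We may assume that $A$ is irreducible of rank at least $2$ and, taking a power, that $x$ is pure. If $x$ lies in a proper parabolic subgroup, Algorithm C finds a fixed center $p$, and $x\in Q_p$ by (Y1) and (Y3). We then continue in $Q_p$. In all other cases the closure is $A$.
\end{proof}

\subsection{The complete algorithm}

We solve a more general problem: given $x,y\in A$ and $I\subset S$, find $g\in A_I$ with $g^{-1}xg=y$. Theorem~\ref{T:main} is the case $I=S$. To {\it search a coset} $eA_Jc$ means to solve this problem for $(e^{-1}xe,\,cyc^{-1},\,J)$.

\medskip
\noindent{\bf Algorithm D.}

Input: Elements $x,y\in A$ and a subset $I\subset S$.

Output: An element $g\in A_I$ with $g^{-1}xg=y$, or `Fail' if there is none.
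\begin{enumerate}
\item If $I=\emptyset$, test whether $x=y$ and stop.

\item If $x$ does not normalize $A_I$, solve $a^{-1}xa'=y$ with $a,a'\in A_I$. If there is no solution, return `Fail'. Otherwise search the coset $(A_I\cap xA_Ix^{-1})\,a$ and stop.

\item Write $x=ar$, with $a\in A_I$ and $r$ a ribbon. Return `Fail' unless $y=br$ with $b\in A_I$. Let $\theta$ be the diagram automorphism of $I$ induced by $r$. Replace $x,y$ by $a\theta,b\theta$ in $\hat A=A_I\rtimes\langle\theta\rangle$, and let $N$ be the order of $W_I\rtimes\langle\theta\rangle$.

\item Apply Algorithm C to the components of $x^N$ and $y^N$ in each irreducible factor $A_K$ of $A_I$ of rank at least $2$. If in some factor exactly one of them has an axis, return `Fail'.

\item If in some factor $A_K$ both have an axis, take all $p\in\mathcal V(x^N)$ and $p'\in\mathcal V(y^N)$ for that factor. Write $\{g\in A_K:gp'=p\}$ as a finite union of sets $Q_pc\langle\Delta_K^2\rangle$. Search all the cosets $(Q_p\times A_{I\setminus K})\,c$ and stop.

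\item Otherwise, search the cosets given by Lemma~\ref{L:elliptic} below.
\end{enumerate}
The searches in steps 5 and 6 are made with the original elements $x,y\in A$.

\begin{lemma}\label{L:elliptic}
In step 6 one can compute, in polynomial time, boundedly many cosets of proper parabolic subgroups of $A_I$, one of which contains a solution if there is any.
\end{lemma}

\begin{proof}
The element $x^N$ is pure. By (Y1), Algorithm C gives a decomposition $x^N=x'z$, where $z=\prod_K\Delta_K^{2j_K}$ runs over the components $K$ of $I$, and each component of $x'$ lies in a proper parabolic subgroup of $A_K$. By (Y3) the decomposition is unique. Since $x$ commutes with $x^N$, it follows that $z$ is central in $\hat A$, and that $x$ normalizes the parabolic closure of $x'$. If there is a solution, the element $y^N=y'z$ has the same central factor. Dividing $x$ and $y$ by the central element $\prod_K\Delta_K^{2\lfloor j_K/N\rfloor}$, we may assume that $z$ is bounded.

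By Proposition~\ref{P:closure} we can conjugate $x$ so that the parabolic closure of $x'$ is some $A_J$, $J\subsetneq I$. Extend $\rho_J$ to $\hat A$ by $\rho_J(g\theta^i)=\rho_J(g)$. The normalizer of $A_J$ in $\hat A$ is again the semidirect product of $A_J$ and a group of ribbons. Write $x=ar$ accordingly. Then $r^N$ is the ribbon part of $z$, so it is bounded.

The group $\hat A$ acts on $A_I=\hat A/\langle\theta\rangle$ by automorphisms of the prefix order. Put
$$
r_i=r^i\cdot1,\qquad u=r_0\wedge\dots\wedge r_{N-1}.
$$
Then $r\cdot u=r_1\wedge\dots\wedge r_N$. Since $r_0=1$ and $\Delta_I^{-C}\preccurlyeq r_N\preccurlyeq\Delta_I^C$, we get $u\Delta_I^{-C}\preccurlyeq r\cdot u\preccurlyeq u\Delta_I^C$. So $u^{-1}ru$ is bounded. For $s\in J$ we have $r_i\preccurlyeq sr_i$ for all $i$, hence $u\preccurlyeq su$. So $u^{-1}su$ is positive of length one, that is, $u^{-1}Ju\subset I$.

After conjugating by $u$, we may therefore assume that the parabolic closure of $x'$ is some $A_J$ and that the ribbon part $r$ of $x$ lies in a fixed finite set. Do the same for $y$, obtaining $J'$ and $r'$.

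A solution conjugates $A_J$ to $A_{J'}$, so it has the form $bc$, with $b\in A_J$ and $c\in A_I$ a ribbon from $J$ to $J'$. Comparing ribbon parts gives $c^{-1}rc=r'$. These ribbons $c$, if they exist, form a coset of the group of ribbons from $J$ to $J$ in $A_I$ which commute with $r$. A subgroup of finite index of this group centralizes $A_J$, and hence centralizes $x$. Multiplying the solution on the left by an element of that subgroup, we can take $c$ in a finite set which depends only on $(I,J,J',r,r')$. There are finitely many such sets, and we keep them in a table. The cosets $A_Jc$, transported back by the two conjugations, are as required.
\end{proof}

\begin{proposition}
Algorithm D is correct and runs in polynomial time.
\end{proposition}

\begin{proof}
We show that, if there is a solution, one of the searched cosets contains one.

In step 2, a solution $g$ satisfies $g^{-1}xg=a^{-1}xa'$. So $ga^{-1}=x\,ga'^{-1}x^{-1}$ lies in $A_I\cap xA_Ix^{-1}$. This is a proper parabolic subgroup of $A_I$, by Lemma~\ref{L:ribbon}.

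In step 3, conjugation by $A_I$ preserves the coset $A_Ix$. Both the old and the new problem ask for $g\in A_I$ with $g^{-1}a\,\theta(g)=b$. In step 4, having an axis is invariant under conjugation.

In step 5, the set of solutions is invariant under left multiplication by $x^N$ and by $\Delta_I^2$. By Proposition~\ref{P:C}, a power of $x^N$ makes the $K$-component of a solution send some $p'$ to some $p$. A power of $\Delta_I^2$ then puts the solution in one of the searched cosets. Step 6 is Lemma~\ref{L:elliptic}.

By Propositions~\ref{P:lists}, \ref{P:C} and~\ref{P:closure}, each call takes polynomial time apart from its recursive calls. So it makes polynomially many of these, on words of polynomial length. Each recursive call lowers $|I|$, so the depth is at most $|S|$, and the total time is polynomial.
\end{proof}

This proves Theorem~\ref{T:main}.

\end{document}
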